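\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\area}{\mathscr H^2}
\newcommand{\vf}{\mathfrak X}
\newcommand{\gen}{\mathfrak g}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\vard}{\mathbf F}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\genus}{genus}
\DeclareMathOperator{\rk}{rk}
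\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\II}{I\!I}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\An}{An}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[Equivariant multiplicity one and weighted index bound]{Multiplicity one and weighted index bound for equivariant min-max free boundary minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider an $n$-parameter Simon--Smith min-max problem in a compact three-manifold with empty or strictly mean convex boundary, equivariant under a finite group of orientation-preserving isometries. We prove that the width is attained by a free boundary minimal surface whose unstable components have multiplicity one and whose equivariant index, counted with multiplicity, is at most $n$. The action need not be free, and the surfaces in the sweepout need not be separating or two-sided.
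\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Our purpose is to determine which components of an equivariant Simon--Smith min-max surface can carry multiplicity, and to prove an index bound that takes the multiplicities into account.

The Simon--Smith theory \cite{Smi82,CDL03} produces minimal surfaces of controlled topology. Its equivariant version, developed by Ketover \cite{Ket16a,Ket16b}, is the source of many examples in $S^3$ and $B^3$. Franz \cite[Theorem 1.10]{Fra23} proved that with $n$ parameters one can find a min-max limit whose \emph{support} has equivariant index at most $n$. That theorem does not restrict the multiplicities. In applications they have been excluded by arguments specific to each construction, as in \cite{Ket16b,CFS22}.

More is known without symmetry. Building on Zhou's solution of the multiplicity one conjecture \cite{Zho20}, Wang and Zhou \cite{WZ23} showed that, for sweepouts of a closed manifold by separating surfaces, components of higher multiplicity are stable. Sarnataro, Stryker, Wang and Zhou \cite{SSWZ26} extended this to manifolds with boundary. Li, Wang and Yao \cite{LWY24} treated certain \emph{free} actions on closed manifolds, again for separating surfaces. For actions with fixed points, T.~Wang \cite{Wan26} has a multiplicity one theorem in the Almgren--Pitts theory, which gives no control on the topology. In the Simon--Smith theory, such a theorem is stated as an expectation by Wang, Wang and Zhou \cite[Section 1.1]{WWZ26}, in the setting of compact Lie groups. We prove it for finite orientation-preserving groups, with or without boundary, together with the index and genus bounds.

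\subsection{Setting and definitions}
Throughout, $(M^3,\gamma)$ is compact, connected and oriented, $\partial M$ is empty or strictly mean convex, and $G$ is a finite group of orientation-preserving isometries. A \emph{surface} is smooth, compact and properly embedded, but possibly disconnected or nonorientable. Closed minimal surfaces count as free boundary minimal surfaces. The genus of a connected nonorientable surface is its number of cross-caps, and the genus is additive over components. For connected $\Gamma$ we set
\[
\gen(\Gamma)=\genus(\Gamma)\ \text{ if $\Gamma$ is orientable},\qquad \gen(\Gamma)=\tfrac12(\genus(\Gamma)-1)\ \text{ otherwise}.
\]
The parameter space is a connected finite cubical complex $J\subset\R^N$ of dimension $n\ge1$, with a subcomplex $J_0$. The case considered in \cite{Fra23} is $J=[0,1]^n$, $J_0=\partial J$.

\begin{definition}
A \emph{$G$-sweepout} is a family $\{\Sigma_t\}_{t\in J}$ of $G$-invariant subsets of $M$, continuous in the sense of varifolds, for which there are finite sets $T\subset J\setminus J_0$ and $P_0\subset M$ such that:
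\begin{enumerate}[label=(\roman*)]
\item for $t\notin T\cup J_0$, the set $\Sigma_t$ is a surface, depending continuously on $t$ in the smooth topology;
\item for $t\in T$, the set $\Sigma_t$ is smooth and properly embedded in $M\setminus P_0$, and $\Sigma_s\to\Sigma_t$ smoothly there as $s\to t$.
\end{enumerate}
Its \emph{$G$-saturation} $\Pi$ consists of the families $\{\Phi_t(\Sigma_t)\}$, where $\Phi\colon J\times M\to M$ is smooth, each $\Phi_t$ is a diffeomorphism commuting with $G$, and $\Phi_t=\mathrm{id}$ for $t\in J_0$. The \emph{width} is
\[
W=\inf_{\{\Lambda_t\}\in\Pi}\ \sup_{t\in J}\area(\Lambda_t).
\]
A \emph{min-max sequence} is a sequence $\Lambda^j_{t_j}$ with $\{\Lambda^j_t\}\in\Pi$ such that both $\sup_t\area(\Lambda^j_t)$ and $\area(\Lambda^j_{t_j})$ tend to $W$.
\end{definition}

We call a connected free boundary minimal surface \emph{strongly stable} if it is two-sided and stable, or one-sided with stable two-sided double cover. Here stability refers to \emph{all} variations, equivariant or not. The equivariant index $\ind_G$ is recalled in Section~\ref{sec:index}.

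\subsection{Main result}

\begin{theorem}\label{thm:main}
Let $\{\Sigma_t\}_{t\in J}$ be a $G$-sweepout with $W>\sup_{t\in J_0}\area(\Sigma_t)$, where $\sup\emptyset=0$. Then there is a min-max sequence of surfaces, all diffeomorphic to one surface $\Sigma_*$, that converges as varifolds to $\Xi=\sum_i m_i\Xi_i$. The $\Xi_i$ are disjoint connected free boundary minimal surfaces, the $m_i$ are positive integers, and the following hold.
\begin{enumerate}[label={\normalfont(\roman*)}]
\item If $m_i\ge2$, then $\Xi_i$ is strongly stable.
\item If $\mathcal I$ indexes one component from each $G$-orbit of components, then
\[
\sum_{i\in\mathcal I}m_i\,\ind_G(G\cdot\Xi_i)\le n .
\]
\item We have $\sum_i m_i\,\gen(\Xi_i)\le\genus(\Sigma_*)$ and $\beta_1(\spt\Xi)\le\beta_1(\Sigma_*)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The metric is arbitrary, and the surfaces of the sweepout may contain axes of rotation. We make no separation hypothesis, so the theorem goes beyond \cite{WZ23,SSWZ26} even for trivial $G$. The exception for stable components in (i) is necessary, also for bumpy metrics; see Remark~\ref{rem:sharp}.
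\end{remark}

\begin{remark}
Estimates as in (iii) are due to Ketover \cite{Ket16b,Ket19} and Franz--Schulz \cite{FS23}. What (iii) adds is that they hold for the limit satisfying (i) and (ii). Our proof of the weighted genus bound does not use Ketover's improved lifting lemma. The factor $\frac12$ in $\gen$, which is absent from the arXiv version of \cite{Fra23}, is the one in \cite{Ket19,FS23}. It accounts, for instance, for tori converging to a doubled Klein bottle.
\end{remark}

\begin{remark}
We do not treat orientation-reversing isometries. For reflections, the underlying regularity theory is not available in general; see \cite[Remark 1.6]{WWZ26}.
\end{remark}

As in \cite{Zho20,WZ23}, we perturb the area by a volume term $\int_\Omega h$. From \cite{WZ23} we take the interior regularity theory and the idea of placing small bumps of both signs on each of finitely many candidate surfaces. In \cite{SSWZ26} these bumps are kept away from $\partial M$. Four further points are needed here.
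\begin{itemize}
\item The region $\Omega$ is chosen only inside small balls on which $G$ acts freely. This removes all hypotheses on separation and on how $G$ acts on the sides.
\item The bumps shrink to points. The limit is then almost minimizing for the area itself, and we never need smooth convergence where $h\neq0$.
\item Equivariant stability does not imply stability along a rotation axis contained in the surface. There we use a local genus bound for the perturbed solutions.
\item The index bound is proved for the perturbed problem, by a short variant of the deformation theorem of Marques--Neves \cite{MN16} which can only shrink the critical set.
\end{itemize}

\subsection{Applications}

\begin{corollary}\label{cor:ricci}
In Theorem~\ref{thm:main}, assume that $\Ric\ge0$ and $\partial M\ne\emptyset$ is strictly convex, or that $\Ric>0$ and $\partial M=\emptyset$. Then $\Xi$ is a connected surface of multiplicity one, with area $W$ and $\ind_G(\Xi)\le n$.
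\end{corollary}

Thus, in $B^3$ and $S^3$, multiplicity can be avoided for every finite orientation-preserving group and every sweepout that satisfies the width inequality. No upper bound on $W$ is required.

\section{Basic notation}

We use the following notation.
\begin{itemize}
\item $\cS$ is the set of points with nontrivial isotropy. It is a finite union of geodesic arcs and circles. The finite set of points where these cross or meet $\partial M$ is $\cS_0$.
\item $\vf(M)$ is the space of vector fields tangent to $\partial M$, and $\vf_G(M)$ is the subspace of equivariant ones. Stationarity refers to $\vf(M)$.
\item $\vard$ is a metric for the weak convergence of varifolds of bounded mass.
\item $B_r(P)$ is the $r$-neighborhood of a set $P$, and $\An(x,r,s)=\{y: r<d(y,G\cdot x)<s\}$.
\item For a free boundary minimal surface, $\nu$ is a local unit normal, $A$ is the second fundamental form and $\eta$ is the outward conormal. The second fundamental form $\II$ of $\partial M$ is negative for $B^3$, as in \cite{Fra23}.
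\item A varifold is \emph{regular} in an open set $U$ if in $U$ it is a smooth, properly embedded free boundary minimal surface with locally constant positive integer multiplicity.
\item $\rk(S)$ is the rank of the intersection form on $H_1(S;\Z_2)$. For connected $S$ it equals $2\gen(S)$ if $S$ is orientable and $2\gen(S)+1$ otherwise. In all cases $\rk(S)\le2\genus(S)$.
\end{itemize}
Since $M$ is oriented, a surface is two-sided exactly when it is orientable. Statement numbers in \cite{Fra23} refer to the arXiv version.

\section{Equivariant index and strong stability}\label{sec:index}

Let $\Gamma$ be a free boundary minimal surface. The second variation along a normal field $Y$ is
\[
Q^\Gamma(Y,Y)=\int_\Gamma|\nabla^\perp Y|^2-(|A|^2+\Ric(\nu,\nu))|Y|^2+\int_{\partial\Gamma}\II(\nu,\nu)|Y|^2 .
\]
If $\Gamma$ is $G$-invariant, $\ind_G(\Gamma)$ is the index of $Q^\Gamma$ on equivariant normal fields. The same formula defines a form $Q_\Gamma$ on \emph{functions}, whether or not $\Gamma$ is two-sided. Its operator is $\mathcal L=\Delta+|A|^2+\Ric(\nu,\nu)$, with boundary operator $\partial_\eta+\II(\nu,\nu)$.

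The first eigenfunction on a connected double cover is even. Hence a connected $\Gamma$ is strongly stable if and only if $Q_\Gamma\ge0$. Since $Q^\Gamma(Y,Y)\ge Q_\Gamma(|Y|,|Y|)$, strongly stable components contribute nothing to $\ind_G$.

Call a closed set $E\subset\Gamma$ \emph{negligible} if it has finitely many accumulation points. Such a set is covered by finitely many arbitrarily small disjoint discs and half-discs. Applying the logarithmic cutoff twice, we can approximate smooth functions and normal fields in $H^1$ by ones vanishing near $E$. This can be done equivariantly if $E$ is $G$-invariant.

\begin{definition}
A varifold $V$ is \emph{$(n+1)$-unstable} in an open set $U$ if there are $X_0,\dots,X_n\in\vf_G(M)$, supported in $U$, such that
\[
A^V(v)=\|(\Psi_v)_\#V\|(M),\qquad v\in\R^{n+1},
\]
has negative definite Hessian at $0$. Here $\Psi_v$ is the time-one flow of $\sum v_iX_i$.
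\end{definition}

The function $A^V$ and its derivatives depend continuously on $V$ and on the metric. So this is an open condition.

\begin{lemma}\label{lem:index}
Let $\Xi$ be $G$-invariant and regular in $M$, and let $P$ be a finite $G$-invariant set. Then $\ind_G(\spt\Xi)\ge n+1$ if and only if $\Xi$ is $(n+1)$-unstable in $M\setminus\overline{B_r(P)}$ for some $r>0$.
\end{lemma}
\begin{proof}
The Hessian of $A^\Xi$ at $0$ is $\sum_i m_iQ^{\Xi_i}$, evaluated on the normal parts of the fields. The weights are positive and constant on orbits, so on equivariant normal fields this form has index $\ind_G(\spt\Xi)$. A negative subspace can be perturbed to vanish near $P$. Its elements then extend, by averaging, to elements of $\vf_G(M)$ that vanish near $P$.
\end{proof}

A $G$-invariant metric is \emph{bumpy} if no $G$-invariant free boundary minimal surface, nor any finite cover of one, has a nontrivial Jacobi field. We need the following known facts.

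\begin{theorem}\label{thm:known}
\begin{enumerate}[label={\normalfont(\alph*)}]
\item Bumpy metrics are dense among smooth $G$-invariant metrics.
\item Let $\gamma_k\to\gamma$ smoothly, and let $\Gamma_k$ be free boundary minimal surfaces for $\gamma_k$ with bounded area and $\beta_1$. Then a subsequence converges to a free boundary minimal surface, smoothly and with finite multiplicity away from a finite set.
\item A bumpy metric has only finitely many $G$-invariant free boundary minimal surfaces with given bounds on area and $\beta_1$.
\end{enumerate}
\end{theorem}

Part (a) is \cite[Theorem B.4]{Fra23}, after White \cite{Whi17}. In (b) and (c), the Morse index is bounded by \cite{EM08,Lim22}, applied to the orientable double cover if necessary. The assertions then follow from the compactness and degeneration theorems of \cite{ACS18}; see also \cite[Theorem 8]{Lim22}.

\section{Convergence with multiplicity}\label{sec:conv}

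In this section $\Xi$ is regular in $M$, the set $P\subset M\setminus\partial M$ is finite and $G$-invariant, and $\gamma_k\to\gamma$ smoothly. We are given $G$-invariant varifolds $V_k\to\Xi$ such that, for each $r>0$ and all large $k$, $V_k$ is regular for $\gamma_k$ outside $\overline{B_r(P)}$.

Let $\Gamma$ be a component of $\Xi$, with multiplicity $m$. Fix a tubular neighborhood $\cN$ of $\Gamma$ whose closure misses the other components and $P\setminus\Gamma$. Identify it with an interval bundle in the normal bundle, in such a way that the fibers are orthogonal to $\Gamma$ and those over $\partial\Gamma$ lie in $\partial M$. By the monotonicity formula, $\spt V_k\cap\cN$ converges to $\Gamma$ in the Hausdorff distance.

We say that $V_k$ \emph{converges graphically away from $E$} if the following holds over each compact subset of $\Gamma\setminus E$. For large $k$, $V_k$ is locally a sum of $m$ graphs $u_k^1\le\dots\le u_k^m$, any two of which coincide or are disjoint, and these tend to $0$ smoothly.

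\begin{lemma}\label{lem:coincide}
Suppose that $V_k$ converges graphically away from a negligible set $E$, and that $\Gamma$ is not strongly stable. Then, for each $r>0$ and large $k$, $V_k$ is $m$ times a single graph in $\cN\setminus\overline{B_r(P)}$. These graphs converge smoothly to $\Gamma$.
\end{lemma}
\begin{proof}
The gap $w_k=u_k^m-u_k^1$ does not depend on the local choice of normal. On a connected compact subset of $\Gamma\setminus E$ it is, for large $k$, either positive or identically zero.

Suppose that it is positive along a subsequence. It solves a linear elliptic problem whose coefficients converge to those of $\mathcal L$ and $\partial_\eta+\II(\nu,\nu)$; see \cite[Section 6]{ACS18}. Normalize $w_k$ at one point. By the Harnack inequality, a subsequence converges to a positive solution $w$ of the limit problem on $\Gamma\setminus E$. For $u$ supported in $\Gamma\setminus E$ we get
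\[
Q_\Gamma(u,u)=\int_\Gamma w^2|\nabla(u/w)|^2\ge0 .
\]
As $E$ is negligible, $\Gamma$ is strongly stable, a contradiction. So all the sheets coincide.

Now let $y\in E\setminus P$. Take a small disc or half-disc in $\Gamma$ around $y$ whose relative boundary misses $E$. No compact free boundary minimal surface lies in a small ball. Hence every component of $\spt V_k$ in the cylinder over this disc reaches the lateral boundary. There we have a single sheet of multiplicity $m$. Thus $V_k=m\Gamma_k$ in the cylinder, where $\Gamma_k\to\Gamma$ with multiplicity one. The convergence is smooth by the regularity theorems of Allard and Gr\"uter--Jost \cite{All72,GJ86}.
\end{proof}

\begin{proposition}\label{prop:graphical}
Let $\gamma_k=\gamma$, and assume:
\begin{enumerate}[label={\normalfont(\alph*)}]
\item for each $r>0$ and large $k$, $V_k$ is not $(n+1)$-unstable outside $\overline{B_r(P)}$;
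\item each point of $\cS\setminus(\cS_0\cup P)$ has a neighborhood in which the genus of $\spt V_k$ is bounded for large $k$, independently of $k$.
\end{enumerate}
Then a subsequence converges graphically away from a negligible set.
\end{proposition}
\begin{proof}
Suppose that a point of $M\setminus(\cS\cup P)$ has no neighborhood in which $\spt V_k$ is stable for all large $k$. Pass to a subsequence that is unstable in balls shrinking to this point, and repeat with a point in another orbit. This can happen at most $n$ times. Otherwise we find $n+1$ unstable balls all of whose translates are disjoint, contradicting (a).

Off $\cS\cup P$ and these finitely many orbits, the curvature estimates for stable surfaces give smooth subconvergence up to the boundary; see \cite{Sch83} and \cite[Theorems 18 and 19]{ACS18}.

Near $\cS\setminus(\cS_0\cup P)$ we apply \cite[Theorem 1.1]{Whi18}. It says that properly embedded minimal surfaces with locally bounded area and genus subconverge smoothly, with multiplicity, away from a discrete set. After a diagonal argument, the set of all exceptional points is closed and can accumulate only at $\cS_0\cup P$.
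\end{proof}

\begin{lemma}\label{lem:cover}
Let $\Gamma^\circ$ be $\Gamma$ minus finitely many disjoint discs and half-discs. Let $S'\subset\cN$ be embedded and cover $\Gamma^\circ$ with degree $d\ge1$. Then $\rk(S')\ge2d\,\gen(\Gamma)$, and every connected surface $S\supset S'$ satisfies $\gen(S)\ge d\,\gen(\Gamma)$.
\end{lemma}
\begin{proof}
The sheets of $S'$ are locally ordered. If $\Gamma$ is two-sided, $S'$ therefore consists of $d$ copies of $\Gamma^\circ$. Otherwise it consists of $\lfloor d/2\rfloor$ copies of the orientable double cover, which has genus $2\gen(\Gamma)$, and of one copy of $\Gamma^\circ$ if $d$ is odd. So $\rk(S')$ equals $2d\,\gen(\Gamma)$ if $S'$ is orientable and $2d\,\gen(\Gamma)+1$ otherwise.

Clearly $\rk(S)\ge\rk(S')$. The inequality is strict if $S'$ is orientable and $S$ is not, since equality would make the intersection form of $S$ alternating. The claim follows.
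\end{proof}

\section{The perturbed functional: regularity and topology}\label{sec:perturbed}

A \emph{slice} is a set $\Lambda_t$ with $\{\Lambda_t\}\in\Pi$ and $t\notin J_0$. For $t\notin T$, its \emph{type} is its diffeomorphism type. For $t\in T$, we fix one of the types occurring arbitrarily close to $t$. There are finitely many types, because $J\setminus(T\cup J_0)$ has finitely many components.

\subsection{Marked sweepouts}
Triangulate $J\setminus J_0$ and pass to the barycentric subdivision. For $a\in\{0,\dots,n\}$, let $\lambda_a$ be the piecewise affine function equal to $1$ at the barycenters of the $a$-simplices and to $0$ at the other vertices. Set $\omega_a=\min\{1,(n+1)\lambda_a\}$. The components of $\{\omega_a>0\}$ are open stars, hence contractible, and
\begin{equation}\label{eq:weights}
\max_a\omega_a\equiv1 .
\end{equation}

Fix a finite family $\mathcal B$ of small geodesic balls in $M\setminus(\cS\cup\partial M)$. We require the closures of the balls $g(B)$, for $(g,B)\in G\times\mathcal B$, to be pairwise disjoint. Give each $B\in\mathcal B$ a \emph{color} $a(B)\in\{0,\dots,n\}$.

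A ball minus a finite set is simply connected. So a slice $\Lambda_t$ has two \emph{sides} in $B$: complementary unions of components of $B\setminus\Lambda_t$, each with boundary $\Lambda_t\cap B$ modulo $2$. The sides vary continuously in $L^1$ and form a double cover of $J\setminus J_0$.

A \emph{marking} of $\{\Lambda_t\}$ is a continuous choice, for each $B\in\mathcal B$, of a side $\Omega_t^B$ over $\{\omega_{a(B)}>0\}$. Markings exist by contractibility. Let $f_t$ be the $G$-invariant function equal to $\omega_{a(B)}(t)\mathbf 1_{\Omega^B_t}$ on each $B\in\mathcal B$, and to zero outside the translates of these balls. We call $(\Lambda_t,f_t)$ a marked slice.

A \emph{state} is a limit $(V,f)$ of marked slices, for varifold and $L^1$ convergence. States of bounded mass form a compact metric space, and $|Df|\le\|V\|$ in each ball.

Let $h$ be smooth, $G$-invariant and compactly supported in the union of the translates of the balls. Define
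\[
F(V,f)=\|V\|(M)-\int_M hf,\qquad W_h=\inf\ \sup_{t\notin J_0}F(\Lambda_t,f_t),
\]
where the infimum runs over all marked sweepouts in $\Pi$. Then $|W_h-W|\le\|h\|_{L^1}$. We always assume
\[
\|h\|_{L^1}<\varepsilon_0:=\tfrac15\Big(W-\sup_{J_0}\area(\Sigma_t)\Big).
\]
For any marked sweepout, $\{t:F\ge W_h-2\varepsilon_0\}$ is then a compact subset of $J\setminus J_0$. Minimizing and min-max sequences for $F$ are defined as for the area. The \emph{critical set} of a minimizing sequence consists of the limit states of its min-max subsequences.

An equivariant isotopy transports the sides of a marked slice by continuity, with the weights $\omega_a(t)$ held fixed. It changes $f$ only in its own support. So the changes of $F$ caused by isotopies with disjoint supports add up, and an isotopy supported off $\spt h$ changes $F$ exactly as it changes the area. Along the flow of $X\in\vf_G(M)$, the derivative of $F$ is
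\[
\delta F_{(V,f)}(X)=\delta V(X)-\int_M f\dv(hX),
\]
which is continuous in the state. A state is \emph{stationary} if this vanishes on $\vf_G(M)$, and hence, by averaging, on $\vf(M)$. In that case
\begin{equation}\label{eq:boundedH}
|\delta V(X)|\le\int|h||X|\,d\|V\|\qquad\text{for all }X\in\vf(M).
\end{equation}

\subsection{Almost minimizing sequences}

\begin{definition}
A marked slice $\Sigma$ is \emph{$\delta$-almost minimizing} in a $G$-invariant open set $U$ if no equivariant isotopy $\Psi_s$, supported in $U$ and with $\Psi_0=\mathrm{id}$, satisfies
\[
F(\Psi_s\Sigma)\le F(\Sigma)+\delta/2^{N+2}\ \text{ for all }s\in[0,1],\qquad F(\Psi_1\Sigma)\le F(\Sigma)-\delta .
\]
An \emph{admissible family} consists of $L=2\cdot3^N$ annuli $\An(x,r_i,s_i)$ with a common center and $r_{i+1}>2s_i$. We call $\Sigma$ \emph{$\delta$-good} if it is $\delta$-almost minimizing in some annulus of every admissible family.

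Given $\delta_j\to0$, a sequence $\Sigma^j$ is \emph{almost minimizing in annuli at $x$} if there is $r(x)>0$ with the following property. For all $0<r<s<r(x)$, the slice $\Sigma^j$ is $\delta_j$-almost minimizing in $\An(x,r,s)$ for all large $j$.
\end{definition}

The next two lemmas are Pitts' combinatorial argument \cite{Pit81}, in the form of \cite[Appendix A]{CGK18} and \cite[Lemma 5.7]{Fra23}. We give proofs because our functional is different.

\begin{lemma}\label{lem:pitts}
Let $0<\delta<\varepsilon_0$. A marked sweepout with $\sup F\le W_h+\delta/2^{N+2}$ has a $\delta$-good slice with $F\ge W_h-\delta$.
\end{lemma}
\begin{proof}
Suppose not, and let $K=\{t:F\ge W_h-\delta\}$. Each $t\in K$ has an admissible family in every annulus of which some isotopy violates the definition. For parameters near $t$, these isotopies raise $F$ by at most $\delta/2^{N+1}$ and end by lowering it by at least $\delta/2$.

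Consider the open cubes $O_p$ of side $2\ell$, centered at the points $p\in\ell\Z^N$, that meet $K$. For small $\ell$ they miss $J_0$, and each has one admissible family that works on all of $O_p\cap J$. A point lies in at most $2^N$ cubes, and a cube meets at most $3^N-1$ others.

We assign one annulus to each cube, so that intersecting cubes receive disjoint annuli. Among the remaining annuli of all unassigned cubes, take one of smallest outer radius $s$ and assign it to its cube. Then delete the annuli meeting it from the families of the unassigned neighboring cubes. The chosen annulus has diameter at most $2s$ in $M/G$. If it met three remaining annuli $i<i'<i''$ of one family, that diameter would exceed $r_{i''}-s_i>3s_i\ge3s$. So each family loses at most $2(3^N-1)<L$ annuli, and the process assigns an annulus to every cube.

Let $\Psi^p$ be the isotopy in the annulus of $O_p$. Let $\phi_p\in C_c^\infty(O_p;[0,1])$ equal $1$ on the concentric closed cube of side $\ell$. Apply the composition of the maps $\Psi^p_{\phi_p(t)}$ to the slice at $t$. For $t\in K$, the functional drops by at least
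\[
\frac\delta2-(2^N-1)\frac{\delta}{2^{N+1}}=\frac{\delta}{2^{N+1}} .
\]
For $t\notin K$, it rises by at most $\delta/2$. The new marked sweepout has $\sup F<W_h$, which is absurd.
\end{proof}

\begin{lemma}\label{lem:annuli}
Let $\Sigma^j$ be $\delta_j$-good, with $\delta_j\to0$, for functionals that may depend on $j$. Then a subsequence is almost minimizing in annuli at every point.
\end{lemma}
\begin{proof}
Consider the annuli with rational radii and center in a countable dense set. Pass to a subsequence such that, in each of them, the almost minimizing property holds for all large $j$ or fails for all large $j$.

If the conclusion fails at $x$, there are $L$ widely separated annuli centered at $x$, in each of which the property fails for infinitely many $j$. Enlarge them slightly to an admissible family from the countable collection. For large $j$, the property then fails in every member of this family, a contradiction.
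\end{proof}

A slice has at most $|P_0|$ singular points. Along a subsequence these converge, and after decreasing $r(x)$ the annuli avoid them for large $j$. By compactness, all points outside a finite set then lie in an annulus where the sequence is smooth and almost minimizing. In a ball whose translates are disjoint, every isotopy extends equivariantly. So in such a ball we recover the usual, nonequivariant almost minimizing property.

\subsection{Regularity}
We use two regularity theorems from the literature. The first concerns the area.

\begin{theorem}\label{thm:reg}
Let $\Sigma^j$ be slices of type $\Sigma_*$ converging to a varifold $V$, and let $U$ be open and $G$-invariant. Suppose that $V$ is stationary in $U$, and that $\Sigma^j$ is almost minimizing for the area in annuli at each point of $U$.
\begin{enumerate}[label={\normalfont(\alph*)}]
\item $V$ is regular in $U$.
\item Let $c$ be a simple closed curve in $(\spt V\cap U)\setminus(\cS\cup\partial M)$, and fix a tubular neighborhood of $c$ in $M$. Along a subsequence, the smooth part of $\Sigma^j$ contains a closed curve in this neighborhood that is homotopic there to a nonzero multiple of $c$.
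\item If $U=M$, then $\beta_1(\spt V)\le\beta_1(\Sigma_*)$.
\end{enumerate}
\end{theorem}

Part (a) is the regularity theorem of \cite{CDL03,Li15,Ket16a,Ket16b}; see \cite[Proposition 5.9]{Fra23} and \cite[Chapter 13]{Fra22}. Part (b) is Simon's lifting lemma \cite[Proposition 2.1]{DLP10}. Part (c) is \cite[Theorems 1.8 and 4.11]{FS23}. These references state (a) and (b) for $U=M$. Their proofs take place in small balls and annuli around the given point or curve and use no hypothesis elsewhere. The regularity theory and the lifting lemma are applied locally in the same way in \cite{WZ23,SSWZ26}.

The second theorem is purely interior and nonequivariant. It is due to Wang--Zhou \cite[Definition 1.15, Lemmas 1.11, 1.14, 1.17 and Sections 3--4]{WZ23} and rests on \cite{SS23}. For the local formulation see also \cite[Theorem 3.18]{LWY24}. We write $H[u]$ for the mean curvature of a graph, with the sign of $-\Delta u$.

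\begin{theorem}\label{thm:WZ}
Let $D$ be a small interior ball and $h$ a smooth function. Let $\Sigma^j$ be smooth in $D$, with sides $\Omega^j$, and almost minimizing there for $\area(\Sigma)-\int_\Omega h$. Suppose that $(\Sigma^j,\Omega^j)$ converges to a pair $(V,\Omega)$ that is stationary for this functional in $D$.

Then each $q\in\spt V\cap D$ has integer density $\theta$. Near $q$, the varifold $V$ is a sum of $C^{1,1}$ graphs $u^1\le\dots\le u^\theta$ through $q$, with the following properties.
\begin{enumerate}[label={\normalfont(\alph*)}]
\item The function $\mathbf 1_\Omega$ changes value across each graph, counted modulo $2$.
\item $|H[u^i]|\le|h|$ almost everywhere on the $i$-th graph.
\item Let $\sigma_+=-1$ if the region above $u^\theta$ lies in $\Omega$, and $\sigma_+=1$ otherwise. Define $\sigma_-$ likewise for the region below $u^1$. Then, almost everywhere on the respective graphs,
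\[
H[u^\theta]\ge\sigma_+h,\qquad H[u^1]\le-\sigma_-h .
\]
\item If $\theta\ge3$ is odd, the graphs coincide near $q$, they are minimal, and $h$ vanishes on them.
\end{enumerate}
\end{theorem}

By (a), $\sigma_+=\sigma_-$ when $\theta$ is even. For $\sigma\in\{\pm1\}$, call $q$ \emph{$\sigma$-loose} if either $\theta\ge3$ is odd, or $\theta$ is even and $\sigma_+=\sigma_-=\sigma$. Every point of density at least two is $\sigma$-loose for some $\sigma$.

\begin{lemma}\label{lem:loose}
Let $O$ be an open set in which $(V,\Omega)$ locally satisfies the conclusion of Theorem~\ref{thm:WZ}, and suppose that $\sigma h\ge0$ in $O$. Then the $\sigma$-loose points form a smooth minimal surface, relatively closed in $O$, on which $h=0$.
\end{lemma}
\begin{proof}
For $C^{1,1}$ graphs, $H[u]-H[u']$ is a linear uniformly elliptic operator with bounded coefficients applied to $u-u'$. So the strong maximum principle and the Hopf lemma are available.

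Let $q$ be loose with even density. By (c), $H[u^\theta]\ge\sigma h\ge0$ and $H[u^1]\le-\sigma h\le0$. Thus $u^\theta-u^1$ is a nonnegative supersolution that vanishes at a point, and so it vanishes identically. The same inequalities now give $H=h=0$ on the common graph. Together with (d), this shows that near every loose point $\spt V$ is a smooth minimal surface of loose points on which $h=0$.

It remains to prove closedness. Represent $V$ near an arbitrary $q\in\spt V$ by graphs through $q$ over a disc $D'$. For $i<i'$, let $U_{ii'}$ be the set of $x\in D'$ such that $(x,u^i(x))$ is loose and the graphs through it are exactly those numbered $i,\dots,i'$. This set is open by the previous paragraph.

Suppose that $\emptyset\ne U_{ii'}\neq D'$. Then some open disc in $U_{ii'}$ has a boundary point $x_0\in D'\setminus U_{ii'}$. By (a), looseness depends only on $i$ and $i'$. So a further graph, say $u^{i'+1}$, meets $u^{i'}$ at $x_0$. The function $w=u^{i'+1}-u^{i'}$ is nonnegative on $D'$, positive in the disc, and zero at $x_0$. In particular $\nabla w(x_0)=0$. In the disc, $H[u^{i'}]=0$ and $h(x,u^{i'}(x))=0$. Hence (b) gives
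\[
\big|H[u^{i'+1}]-H[u^{i'}]\big|\le|h(x,u^{i'+1}(x))|\le Cw .
\]
This contradicts the Hopf lemma. So each $U_{ii'}$ is empty or all of $D'$. Consequently, if loose points accumulate at $q$, then $q$ is loose.
\end{proof}

\subsection{Topology of the regular part}

\begin{lemma}\label{lem:topology}
Assume the hypotheses of Theorem~\ref{thm:reg}.
\begin{enumerate}[label={\normalfont(\alph*)}]
\item Let $D\Subset U$ be a small ball, centered on $\cS\setminus\cS_0$, that meets $\cS$ in a single arc. Then $\genus(\spt V\cap D)\le\frac12\beta_1(\Sigma_*)+1$.
\item Let $S\subset\spt V\cap U$ be a compact subsurface on which $V$ has multiplicity one. Then $\rk(S)\le\rk(\Sigma_*)$.
\end{enumerate}
\end{lemma}
\begin{proof}
A singular slice may be replaced by a nearby smooth slice of type $\Sigma_*$ from the same sweepout. This preserves the limit, the limits of the sides, and the lifted curves.

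For a closed curve $c$ in the interior of $\spt V\cap U$, let $R(c)$ be the band formed by the normal segments of small fixed length centered on $c$. Its boundary is disjoint from $\spt V$. Given finitely many bands, we can move them all by one small diffeomorphism, depending on $j$, so that their boundaries miss $\Sigma^j$.

To see this, take a finite-dimensional family $\psi_y$ of diffeomorphisms close to the identity such that $y\mapsto\psi_y(x)$ is a submersion for all $x$ near the bands. By the coarea formula, the measure of the set of bad $y$ is bounded by a constant times the area of $\Sigma^j$ near the boundary curves. This tends to zero. By Sard's theorem we may also make $\Sigma^j$ transverse to the bands and to their segments of intersection.

(a) The surface $\spt V\cap D$ is orientable and invariant under a rotation about the arc $\cS\cap D$. It therefore contains the arc or meets it in a discrete set. In either case, removing the arc lowers the genus by at most one.

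Suppose that what remains has genus at least $g$. Choose simple closed curves $c_1,\dots,c_{2g}$ in it with invertible intersection matrix. Intersection with the moved band $R(c_i)$ defines a class in $H^1(\Sigma^j;\R)$. Let $\tilde c_k\subset\Sigma^j$ be the curve given by Theorem~\ref{thm:reg}(b), homotopic to $n_kc_k$ with $n_k\ne0$. The $i$-th class takes the value $n_k(c_i\cdot c_k)$ on $\tilde c_k$, up to a fixed sign. So the $2g$ classes are independent, and $2g\le\beta_1(\Sigma_*)$.

(b) Choose closed curves $c_i$ representing a basis of $H_1(S;\Z_2)$, and perturbed copies $c_k'$ transverse to them. We may assume that each crossing point has a small ball around it in which Theorem~\ref{thm:WZ} applies, with $h=0$ and with some choice of sides $\Omega^j$.

The set $R(c_i)\cap R(c_k')$ consists of one normal segment for each crossing. The multiplicity is one, so by Theorem~\ref{thm:WZ}(a) the endpoints of this segment lie on opposite sides of the limit. Since $\Omega^j\to\Omega$ in $L^1$, for most $y$ the moved endpoints lie on opposite sides of $\Sigma^j$. Each moved segment then meets $\Sigma^j$ an odd number of times. Therefore the closed curves $\Sigma^j\cap R(c_i)$ and $\Sigma^j\cap R(c_k')$ have intersection number $c_i\cdot c_k'$ modulo $2$. This gives $\rk(\Sigma_*)\ge\rk(S)$.
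\end{proof}

\section{Deformation theorem}

The next result plays the role of \cite[Deformation Theorem A]{MN16} and \cite[Theorem 6.5]{Fra23}, and it also provides the pull-tight. Because the critical set only shrinks, it can be iterated over a compact set of states.

\begin{theorem}\label{thm:deformation}
Let $x=(V,f)$ be a state. Suppose that $x$ is not stationary, or that $V$ is $(n+1)$-unstable in $M\setminus\spt h$. Then $x$ has a neighborhood $\mathcal U$ with the following property. Given a minimizing sequence for $F$ with critical set $C$, there is another one whose critical set is contained in $C\setminus\mathcal U$.
\end{theorem}
\begin{proof}
Denote the state of the $j$-th sweepout at $t$ by $x^j_t$. We first find constants $\rho,\tau,c>0$, flows $\Psi_v$, and smooth unit vectors $e_j(t)$ such that
\begin{equation}\label{eq:drop}
F\big(\Psi_{\tau se_j(t)}\,x^j_t\big)\le F(x^j_t)+\tfrac1j-cs^2
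\qquad\text{if }d(x^j_t,x)\le2\rho,\ 0\le s\le1 .
\end{equation}
The constants depend only on $x$.

If $x$ is not stationary, let $\Psi_v$, $v\in\R$, be the flow of an equivariant field $X$ with $\delta F_x(X)<0$, and let $e_j=1$. Then \eqref{eq:drop} follows from the continuity of $\delta F$.

Otherwise, let $\Psi_v$, $v\in\R^{n+1}$, come from the definition of instability. It does not change the volume term. For $V'$ near $V$ and $|v|\le\tau\le1$, we have
\[
A^{V'}(v)\le A^{V'}(0)+\nabla A^{V'}(0)\cdot v-c'|v|^2
\]
with a uniform $c'>0$. Let $\xi_j(t)\in\R^{n+1}$ be the gradient $\nabla A^{V'}(0)$ for the $j$-th sweepout at $t$. This is continuous on $J$. The image of $J$ under a smooth map to $\R^{n+1}$ has measure zero. So there is a smooth map $\tilde\xi_j$, nowhere zero on $J$, with $|\tilde\xi_j-\xi_j|\le1/j$. Put $e_j=-\tilde\xi_j/|\tilde\xi_j|$. Then $\xi_j\cdot e_j\le1/j$, which gives \eqref{eq:drop}.

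Choose a smooth $\phi_j\colon J\to[0,1]$ that equals $1$ where $F(x^j_t)\ge W_h-\varepsilon_0$ and $d(x^j_t,x)\le\rho$. We require its support to lie in the set where $F(x^j_t)>W_h-2\varepsilon_0$ and $d(x^j_t,x)<2\rho$. Apply $\Psi_{\tau\phi_j(t)e_j(t)}$ to the slice at $t$. By \eqref{eq:drop}, this produces a minimizing sequence of marked sweepouts in $\Pi$.

Consider a convergent min-max subsequence of it, with parameters $t_j$. Then \eqref{eq:drop} forces $\phi_j(t_j)\to0$ and $F(x^j_{t_j})\to W_h$. So $x^j_{t_j}$ has the same limit, which therefore belongs to $C$. For large $j$ we have $\phi_j(t_j)<1$, hence $d(x^j_{t_j},x)>\rho$. We take $\mathcal U$ to be the open ball of radius $\rho$ about $x$.
\end{proof}

\begin{proposition}\label{prop:existence}
There is a min-max sequence for $F$, consisting of $\delta_j$-good slices with $\delta_j\to0$, that converges to a stationary state $(V,f)$ such that $V$ is not $(n+1)$-unstable in $M\setminus\spt h$.
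\end{proposition}
\begin{proof}
Let $\mathcal A$ be the set of all limits of min-max sequences for $F$ that consist of $\delta_j$-good slices for some $\delta_j\to0$. By a diagonal argument $\mathcal A$ is closed, hence compact. By Lemma~\ref{lem:pitts}, it meets the critical set of every minimizing sequence.

If the proposition fails, Theorem~\ref{thm:deformation} applies to every element of $\mathcal A$. Cover $\mathcal A$ by finitely many of the resulting neighborhoods, and apply the theorem once for each. This gives a minimizing sequence whose critical set misses $\mathcal A$, a contradiction.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In Steps 1--5 we assume that $\gamma$ is bumpy.

\medskip
\emph{Step 1: the perturbations.}
Let $b$ be the largest $\beta_1$ of a type of slice. Let $\mathcal M$ be the set of components of $G$-invariant free boundary minimal surfaces with area at most $W$ and $\beta_1\le b$. It is finite by Theorem~\ref{thm:known}(c).

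Choose a representative $\Gamma$ of each $G$-orbit in $\mathcal M$. Choose points $p_{\Gamma,0},\dots,p_{\Gamma,n}$ of $\Gamma\setminus(\cS\cup\partial M)$ that lie in distinct orbits and on no other element of $\mathcal M$. This is possible because distinct connected minimal surfaces meet in a nowhere dense set. Let $\mathcal B$ consist of a small ball $B^{\Gamma,a}$ of color $a$ around each $p_{\Gamma,a}$. Let $P$ be the union of the orbits of these points.

For large $l$, choose a smooth $G$-invariant function $h_l$ supported in $B_{1/l}(P)$, with $|h_l|\le1$, of the following form. In each $B^{\Gamma,a}$ it equals $h^+-h^-$. The functions $h^\pm\ge0$ are supported in disjoint closed balls $D^\pm\subset B_{1/l}(p_{\Gamma,a})$ centered on $\Gamma$, and they are positive at the centers.

For $k\ge l$, let $(V_{l,k},f_{l,k})$ be given by Proposition~\ref{prop:existence} with $h=h_l/k$. By Lemma~\ref{lem:annuli}, we may assume that its min-max sequence is almost minimizing in annuli at every point. We now pass to subsequences, first within each min-max sequence, then in $k$, then in $l$. Using also \eqref{eq:weights}, we arrange that:
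\begin{itemize}
\item all slices in these sequences have the same type $\Sigma_*$;
\item for one color $a$, all their parameters satisfy $\omega_a(t)=1$;
\item $V_{l,k}\to V_l$ as $k\to\infty$, with $\vard(V_{l,k},V_l)\le1/l$ for all remaining $k$;
\item $V_l\to\Xi$ as $l\to\infty$.
\end{itemize}
By \eqref{eq:boundedH}, $V_l$ and $\Xi$ are stationary. They have mass $W$. For any choice of $k(l)$, the \emph{diagonal sequence} $V_{l,k(l)}$ converges to $\Xi$.

\medskip
\emph{Step 2: regularity and index of $\Xi$.}
Take a diagonal sequence. For each $l$, pick a slice far enough along the min-max sequence of $V_{l,k(l)}$. We obtain a min-max sequence $\Sigma^l\to\Xi$ for the area, in which $\Sigma^l$ is $\delta_l$-good for the $l$-th functional and $\delta_l\to0$.

Apply Lemma~\ref{lem:annuli}, and decrease $r(x)$ so that the closures of the annuli miss the finite set $P$. Each such annulus misses $\spt h_l$ for large $l$. So a subsequence of $\Sigma^l$ is almost minimizing in annuli \emph{for the area}, at every point of $M$.

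By Theorem~\ref{thm:reg}, $\Xi$ is regular and $\beta_1(\spt\Xi)\le\beta_1(\Sigma_*)$. In particular, its components belong to $\mathcal M$. Singular slices among the $\Sigma^l$ can now be replaced by nearby smooth ones of type $\Sigma_*$. Since $(n+1)$-instability is an open condition, Lemma~\ref{lem:index} gives
\begin{equation}\label{eq:ind}
\ind_G(\spt\Xi)\le n .
\end{equation}

Theorem~\ref{thm:reg} and Lemma~\ref{lem:topology} also apply to each $V_{l,k}$, with $U=M\setminus\spt h_l$. So every diagonal sequence satisfies the hypotheses of Section~\ref{sec:conv} and of Proposition~\ref{prop:graphical}. A conclusion that holds, after extraction, for every subsequence of every diagonal sequence holds for large $l$ uniformly in $k$.

From now on, $\Gamma$ is a component of $\Xi$ with multiplicity $m$ and tubular neighborhood $\cN$. By symmetry, we may assume that it is the chosen representative of its orbit. The sets $\spt V_{l,k}\cap\cN$ converge to $\Gamma$ as $l\to\infty$, uniformly in $k$.

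\medskip
\emph{Step 3: for large $l$, we have $\spt V_l\cap\cN\subset\Gamma$.}
Suppose first that $\Gamma$ is strongly stable. The metric is bumpy, so $Q_\Gamma$ is positive definite. Hence there is $\varphi>0$ with
\[
-\mathcal L\varphi=1\ \text{ in }\Gamma,\qquad\partial_\eta\varphi+\II(\nu,\nu)\varphi=1\ \text{ on }\partial\Gamma .
\]
Let $z$ be the fiber coordinate, and put $\cN_\tau=\{|z|\le\tau\varphi\}$. For $0<\tau\le\tau_0$, the surface $\{|z|=\tau\varphi\}$ has mean curvature at least $\tau/2$, pointing into $\cN_\tau$. It meets $\partial M$ at an acute angle, measured inside $\cN_\tau$.

For large $l$ and all $k$, the set $\spt V_{l,k}\cap\cN$ lies in the interior of $\cN_{\tau_0}$. Let $\tau$ be least such that it lies in $\cN_\tau$, and suppose that $\tau>2/k$. There is no contact with $\{|z|=\tau\varphi\}$ on $\partial M$, because there $V_{l,k}$ is smooth and orthogonal to $\partial M$. There is no interior contact, by \eqref{eq:boundedH} and the maximum principle for varifolds with bounded mean curvature \cite{Whi10}. Thus $\tau\le2/k$. Letting $k\to\infty$ proves the claim in this case.

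Suppose now that $\Gamma$ is not strongly stable, and fix a small $\rho>0$. Apply Proposition~\ref{prop:graphical} and Lemma~\ref{lem:coincide}. For large $l$ and all $k$, $V_{l,k}$ is $m$ times a single graph in $\cN\setminus\overline{B_{\rho/2}(P)}$. These graphs tend smoothly to zero as $l\to\infty$, uniformly in $k$. Hence $V_l$ is there $m$ times the graph of some $u_l$, with $u_l\to0$ smoothly.

Let $D\subset\Gamma$ be the disc of radius $\rho$ around a point of $P\cap\Gamma$. It is strictly stable for Dirichlet conditions. By the implicit function theorem, for large $l$ there are minimal graphs $v_{l,\tau}$ over $D$ with boundary values $u_l+\tau$, for $|\tau|\le\tau_1$. They foliate a neighborhood of $\overline D$ in the cylinder over $\overline D$, of size independent of $l$; see \cite[Appendix]{Whi87}.

Regard $\tau$ as a function on the part of $\spt V_l$ in this cylinder. It vanishes on the lateral boundary. Suppose it had a positive maximum or a negative minimum. By the strong maximum principle for stationary varifolds \cite{SW89,Whi10}, $\spt V_l$ would contain the whole corresponding leaf, including its boundary. This is impossible. So in the cylinder $V_l$ is supported on the graph of $v_{l,0}$.

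By the constancy theorem, $V_l=m\Gamma_l$ in $\cN$, where the $\Gamma_l$ are free boundary minimal surfaces converging smoothly to $\Gamma$. Since $\Gamma$ has no nontrivial Jacobi field, $\Gamma_l=\Gamma$ for large $l$.

\medskip
\emph{Step 4: the sheets separate.}
Let $p=p_{\Gamma,a}$, and fix a small $\rho>0$ with $B_{3\rho}(p)\subset\cN\cap B^{\Gamma,a}$. Fix $l>2/\rho$ large enough for Step 3. We claim that, for large $k$,
\begin{equation}\label{eq:one}
V_{l,k}\text{ has multiplicity one in }B_{2\rho}(p)\setminus\overline{B_\rho(p)} .
\end{equation}

Since $\omega_a=1$ along the min-max sequences, $f_{l,k}$ is the indicator function of a set $\Omega_k$ in $B^{\Gamma,a}$. Theorem~\ref{thm:WZ} applies to $(V_{l,k},\Omega_k)$, with $h=h_l/k$, near every point of this ball outside a finite set $E_k$.

Suppose that \eqref{eq:one} fails for infinitely many $k$. The varifolds are regular in the annulus, so we find points $q_k\notin E_k$ in it of density at least two. Along a subsequence, they are $\sigma$-loose for one sign $\sigma$. Let $O=B_{3\rho}(p)\setminus D^{-\sigma}$, so that $\sigma h_l\ge0$ in $O$. Let $S_k$ be the set of $\sigma$-loose points in $O\setminus E_k$. By Lemma~\ref{lem:loose}, it is a properly embedded minimal surface in $O\setminus E_k$, and
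\begin{equation}\label{eq:avoid}
h_l=0\quad\text{on }S_k .
\end{equation}

The area measure of $S_k$ is bounded by $\|V_{l,k}\|$, which has bounded area ratios by \eqref{eq:boundedH}. A cutoff around $E_k$ therefore shows that $S_k$ is stationary in $O$. A subsequence converges to a stationary varifold in $O$. The limit is nonzero, by the monotonicity formula at $q_k$. By Step 3, it is supported in the connected surface $\Gamma\cap O$. By the constancy theorem, its support is all of $\Gamma\cap O$.

In particular, $S_k$ enters every neighborhood of the center of $D^\sigma$ for large $k$. Since $h_l\ne0$ at that center, this contradicts \eqref{eq:avoid}. The claim is proved.

\medskip
\emph{Step 5: conclusion for bumpy metrics.}
Choose a diagonal sequence that satisfies \eqref{eq:one} for every component. By Proposition~\ref{prop:graphical}, a subsequence converges graphically away from a negligible set. If $\Gamma$ is not strongly stable, Lemma~\ref{lem:coincide} says that $V_{l,k(l)}$ is $m$ times a single sheet in the annulus. Then \eqref{eq:one} gives $m=1$. This proves (i). Strongly stable components have index zero, so (ii) follows from (i) and \eqref{eq:ind}.

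For each component $\Xi_i$, remove small discs and half-discs covering the negligible set and $P\cap\Xi_i$, and call the result $\Xi_i^\circ$. For large $l$, the part $S_i$ of $\spt V_{l,k(l)}$ over $\Xi_i^\circ$ is a covering. Each component of $S_i$ has constant multiplicity and passes through the annulus in \eqref{eq:one}, or through its translate. So $S_i$ has multiplicity one and degree $m_i$. By Lemma~\ref{lem:cover} and Lemma~\ref{lem:topology}(b),
\[
2\sum_i m_i\,\gen(\Xi_i)\le\rk\Big(\bigcup_iS_i\Big)\le\rk(\Sigma_*)\le2\genus(\Sigma_*).
\]
Together with Step 2, this proves (iii).

\medskip
\emph{Step 6: arbitrary metrics.}
By Theorem~\ref{thm:known}(a), there are bumpy metrics $\gamma_k\to\gamma$. Their widths converge to $W$, since the area of any set changes by a factor tending to $1$. For large $k$, the boundary is still strictly mean convex and the width inequality still holds. Let $\Xi^k$ be the varifold constructed above for $\gamma_k$. We may assume that $\Sigma_*$ does not depend on $k$.

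The number of components of $\Xi^k$ and their multiplicities are bounded, by the monotonicity formula. By Theorem~\ref{thm:known}(b), a subsequence converges graphically away from a finite set to a regular varifold $\Xi$ of mass $W$. A diagonal choice gives a min-max sequence for $\gamma$, of type $\Sigma_*$, that converges to $\Xi$. Lemma~\ref{lem:index} and the openness of instability give \eqref{eq:ind}.

Suppose that a component $\Gamma$ of $\Xi$ has multiplicity $m\ge2$ and is not strongly stable. By Lemma~\ref{lem:coincide} with $P=\emptyset$, we have $\Xi^k=m\Gamma_k$ near $\Gamma$, where $\Gamma_k\to\Gamma$ smoothly. Each $\Gamma_k$ is strongly stable by Step 5. Hence so is $\Gamma$, a contradiction. This proves (i), and (ii) follows as before.

Finally, let $\Gamma$ be any component of $\Xi$, with multiplicity $m$. Let $S_\alpha$ be the components of $\Xi^k$ near $\Gamma$, with multiplicities $\mu_\alpha$ and degrees $d_\alpha\ge1$ over $\Gamma^\circ$. Then $\sum\mu_\alpha d_\alpha=m$, and Lemma~\ref{lem:cover} gives
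\[
\sum_\alpha\mu_\alpha\,\gen(S_\alpha)\ge m\,\gen(\Gamma).
\]
Moreover, every loop in $\Gamma$ is homotopic to a loop in $\Gamma^\circ$, some multiple of which lifts to $S_\alpha$. So the projection $H_1(S_\alpha;\R)\to H_1(\Gamma;\R)$ is onto. Summing over $\Gamma$, both bounds in (iii) pass from $\Xi^k$ to $\Xi$.
\end{proof}

\section{Curvature conditions and an example}

\begin{proof}[Proof of Corollary~\ref{cor:ricci}]
In the first case, $M$ contains no closed minimal surface, and any two free boundary minimal surfaces intersect \cite[Lemmas 2.2 and 2.4]{FL14}. In the second case, any two closed minimal surfaces intersect by Frankel's theorem. So $\spt\Xi$ is a connected surface $\Gamma$. In both cases $Q_\Gamma(1,1)<0$, so $\Gamma$ is not strongly stable. The corollary follows from Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}
In this situation, the convergence in Step 6 is smooth with multiplicity one. So $\Xi$ is diffeomorphic to the limit of an almost minimizing min-max sequence for a nearby metric. For orientable sweepouts, the bound of \cite[Theorem 1.9]{FS23} on the sum of the genus and boundary complexities therefore holds for $\Xi$ as well.
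\end{remark}

\begin{remark}\label{rem:sharp}
Higher multiplicity of stable components can be unavoidable. Let $G$ be trivial. On $M=S^2\times S^1$, take a warped product of positive scalar curvature whose warping function has a unique, nondegenerate minimum, and perturb it to a bumpy metric. The homology class of the fiber then has a unique area minimizer, a sphere $S_0$ of area $A_0$. By compactness, there is $c>0$ such that every cycle in this class that encloses volume $\frac12\Vol(M)$ with $S_0$, modulo $\Vol(M)$, has area at least $A_0+c$.

Consider a one-parameter sweepout by $m\ge2$ disjoint spheres. All of them start and end very close to $S_0$, and exactly one travels around $S^1$. A loop of diffeomorphisms changes the volumes swept out by the $m$ spheres by the same multiple of $\Vol(M)$. So in every element of $\Pi$ some sphere passes through a position of half volume. Hence $W\ge mA_0+c$, and the width inequality holds.

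By \cite{CKM17}, this metric has only finitely many connected embedded minimal surfaces of index at most one. Once $mA_0$ exceeds their total area, every min-max limit whose support has index at most one has a component of multiplicity at least two.
\end{remark}

\end{document}
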